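\documentclass{article}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lm}[theorem]{Lemma}
\newtheorem{co}[theorem]{Corollary}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\pf}{\noindent{\bf Proof:} }
\newcommand{\qed}{\hfill\rule{2.1mm}{2.1mm}\medskip}

\begin{document}
\title{{\bf Entire curves and measure hyperbolicity for Calabi-Yau hypersurfaces near the large complex limit}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
For every $n\geq 3$ we prove that a nonempty open set of smooth Calabi-Yau hypersurfaces in $\mathbb{P}^{n+1}$ fails to be measure hyperbolic, as conjectured by Kobayashi. In particular this holds for an open set of quintic threefolds. The hypersurfaces lie near the large complex limit. Both the Kobayashi pseudovolume and the Kobayashi pseudodistance vanish on the generic region of the SYZ picture, which carries almost all of the Ricci-flat volume. The proof lifts straight lines of the SYZ base to infinitely long holomorphic cylinders.
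\end{abstract}

\section{Introduction}
Let $X$ be a compact complex manifold of dimension $n$. The {\bf Kobayashi pseudodistance} $d_X$ is the largest pseudodistance for which every holomorphic map from the Poincar\'e disc to $X$ decreases distances. It vanishes along every entire curve. The {\bf Kobayashi-Eisenman pseudovolume} $\Psi_X$ is defined similarly from maps of the unit polydisc $\mathbb{D}^n$. It vanishes at $p$ exactly when there are holomorphic maps $(\mathbb{D}^n,0)\to(X,p)$ with arbitrarily large Jacobian at $0$, measured in a fixed chart at $p$. One calls $X$ {\bf measure hyperbolic} if every nonempty open set has positive $\Psi_X$-measure. Manifolds of general type are measure hyperbolic. Kobayashi's conjectures predict that no other projective manifold is, and that $d_X$ vanishes on Calabi-Yau manifolds (see \cite{Ko,V1}).

For projective K3 surfaces both statements hold because these surfaces are swept out by elliptic curves \cite{GG,MM}. The vanishing of $d_X$ is also known for many hyperk\"ahler manifolds \cite{KLV}. The standard open case is the general quintic threefold. If Clemens' conjecture is true, it is not swept out by elliptic curves \cite{V1}. Voisin \cite{V2} proved for many Calabi-Yau varieties the vanishing of a smaller pseudovolume, in which maps are replaced by correspondences. To our knowledge, the vanishing of $\Psi_X$ itself, or of $d_X$, on an open subset of $X$ has not been proved for any open set of smooth Calabi-Yau hypersurfaces in $\mathbb{P}^{n+1}$ with $n\geq3$.

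Our approach comes from mirror symmetry. For a form $P$ of degree $n+2$ let
\[
X_t=\{z_0z_1\cdots z_{n+1}=tP(z)\}\subset\mathbb{P}^{n+1}.
\]
The large complex limit $X_0$ is a union of toric varieties, with moment image the boundary $\partial\Delta$ of a simplex. In the picture of \cite{SYZ,KS}, $X_t$ is fibred by special Lagrangian tori over an affine manifold, and holomorphic curves follow straight lines in the base. Ruan \cite{R} constructed such tori for a toric K\"ahler metric by deformation from $X_0$. His main contribution concerned the region near the vertices of $\partial\Delta$. For $0<\delta<\frac1{n+1}$ we use the following part of that region:
\[
V_{t,\delta}=\bigcup_i\{z\in X_t:\ |z_j|<|t|^\delta|z_i|\ \mbox{ for all } j\neq i\}.
\]
For general $P$ its share of the Ricci-flat volume tends to $(1-(n+1)\delta)^n$ as $t\to0$ \cite{BJ,HJMM}. Li \cite{L1,L2}, with an algebraic input of Blum and Liu \cite{BL}, has now constructed special Lagrangian fibrations for the Ricci-flat metric on most of the volume.

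These results describe $X_t$ up to errors that tend to zero with $t$. We ask what the picture says about the complex geometry of one fixed $X_t$. To answer this we must follow a straight line for infinite time, during which the errors accumulate. We show that they can be corrected as they arise.

\begin{theorem}\label{main}
Let $n\geq3$. For almost every form $P_0$ of degree $n+2$ and every $0<\delta<\frac1{n+1}$, there are $t_0>0$ and a neighborhood $\mathcal U$ of $P_0$ with the following property. If $P\in\mathcal U$, $0<|t|<t_0$ and $X_t$ is smooth, then:
\begin{enumerate}
\item $\Psi_{X_t}$ vanishes at every point of $V_{t,\delta}$.
\item Through every point of $V_{t,\delta}$ pass $n$ holomorphic curves $\C^*\to X_t$ with linearly independent tangent vectors.
\item $d_{X_t}(p,p')=0$ for all $p,p'\in V_{t,\delta}$.
\end{enumerate}
\end{theorem}

\begin{co}\label{open}
For every $n\geq3$, the smooth hypersurfaces of degree $n+2$ in $\mathbb{P}^{n+1}$ that are not measure hyperbolic contain a nonempty open set for the Euclidean topology.
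\end{co}

Several ideas in the proof have precedents. Lines in $X_0$ that meet $\{P=0\}$ along the double locus are the basic curves in \cite{Ka,Ni}. The maps they induce are volume preserving correspondences, like those of \cite{V2}. The use of shears comes from Anders\'en-Lempert theory \cite{AL,Va}. Keeping an orbit in a compact set by choosing among several maps is the covering argument for blenders \cite{BD}, which was applied to jets in \cite{Be} and to frames in \cite{FNR}. Infinite gluing of holomorphic curves appears in \cite{Go}.

\medskip
\noindent{\bf Remark:} We do not prove that $d_{X_t}$ or $\Psi_{X_t}$ vanishes outside $V_{t,\delta}$, and we say nothing about hypersurfaces far from the large complex limit. The Fermat polynomial is not one of our $P_0$. The proof uses none of the results on special Lagrangians quoted above.

\section{Overview of the construction}
Put $m=n-1$ and $N=n+2=m+3$. Choose three of the homogeneous coordinates and call them $x_0,x_1,x_2$, with indices modulo $3$. Call the others $y_1,\dots,y_m$. Let $o_k$ be the coordinate point where $x_k\neq0$. The three lines $L_k=\{x_k=0,\ y=0\}$ form a triangle, and $L_k$ joins $o_{k+1}$ to $o_{k+2}$. Parametrize $L_k$ by $x_{k+1}=1$, $x_{k+2}=\zeta$. Let $f_k(\zeta)$ and $P_{k,i}(\zeta)$ be the restrictions of $P$ and $\partial P/\partial y_i$ to $L_k$. For distinct simple nonzero roots $\sigma,\sigma'$ of $f_k$ put
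\[
c_{k,i}(\sigma,\sigma')=\Bigl(1-\frac{\sigma'}{\sigma}\Bigr)\frac{P_{k,i}(\sigma')}{\sigma'f_k'(\sigma')}.
\]
We call $P$ {\bf general} if the following hold for every choice of $x_0,x_1,x_2$.
\begin{itemize}
\item[(G1)] $P(o_k)\neq0$, and $f_k$ has $N$ distinct roots, for each $k$.
\item[(G2)] The ratios of the roots of $f_0$ generate a dense subgroup of $\C^*$.
\item[(G3)] $c_{0,i}(\sigma,\sigma')\neq c_{0,i}(\sigma,\sigma'')$ for all $i$ and all distinct roots $\sigma,\sigma',\sigma''$ of $f_0$.
\end{itemize}
Almost every $P$ is general. For (G2), note that only countably many continuous characters of $\C^*$ are trivial on a given number of modulus $\neq1$, and each nontrivial character has a kernel of measure zero. For (G3), note that $P_{0,i}$ is an arbitrary polynomial of degree at most $N-1$, independent of $f_0$. We fix a general $P_0$ and let $P$ range over a small neighborhood of it.

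Our cylinders wind around the triangle forever. Near $L_k$ they are made of annuli, which we call links. A link is labelled by a choice of $m$ roots of $f_k$. It changes the transverse position $u=\log y$ by a map that is close to a translation depending on the label.

When links are glued near the vertices, the nonconstant Fourier modes of the error decay along the cylinder. The constant mode does not decay and makes $u$ drift. We cancel the drift by choosing each label according to the current position. The labels give enough freedom to keep the whole $n$-jet of a transverse family bounded. A chain of length $\ell$ then has a transverse polydisc of radius about $\ell^{-1/n}$. This produces maps from $\mathbb{D}^n$ with Jacobian about $\ell\cdot\ell^{-(n-1)/n}$, which tends to infinity.

Section 3 constructs the links, and section 4 sets up the gluing equations. Section 5 solves them one link at a time. Section 6 chooses the labels. Section 7 proves the results of the introduction.

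\section{Fixed point theorems and annuli along the edges of $\partial\Delta$}
\subsection{Fixed points and jets}
We will use the following case of the Earle-Hamilton theorem \cite{EH}.

\begin{theorem}\label{EH}
A holomorphic map from an open ball of a complex Banach space into the concentric ball of half the radius has a unique fixed point. If the map depends holomorphically on a parameter, so does the fixed point.
\end{theorem}

Write $\T=\C/2\pi i\Z$, and use the maximum norm on $\C^m$. A {\bf jet} is a polynomial in $q=(q_1,\dots,q_m)$ taken modulo $(q)^{n+1}$, with coefficients in a Banach space. We also allow the constant term to lie in $\T^m$. The distance between jets is the sum of the distances between their coefficients. The {\bf size} of a jet is the norm of its nonconstant part.

Holomorphic maps act on jets by Taylor expansion. Suppose a holomorphic map is bounded by $c$ on a unit ball. Consider jets of size at most $M$ whose constant term lies in the ball of radius $\frac12$. By the Cauchy estimates, the action on these jets is bounded by $C(M)c$ and has Lipschitz constant at most $C(M)c$.

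\subsection{Coordinates near the vertices}
In {\bf chart $k$} we set $x_{k+1}=1$, $a=x_{k+2}$, $b=x_k$, and require $a,b,y$ to be small. The equation of $X_t$ is $ab\,y_1\cdots y_m=tP$, and $P$ is bounded away from zero. When $t/(ay_1\cdots y_m)$ is small, the equation has a unique small solution $b$. Thus $(\log a,\log y)\in\T^n$ are coordinates on this part of $X_t$. With a suitable normalization, the holomorphic volume form is
\begin{equation}\label{Om}
\Omega=\frac{d\log a\wedge d\log y_1\wedge\cdots\wedge d\log y_m}{1-b\,\partial_bP/P}
\end{equation}
in all three charts. The signs agree because a cyclic permutation of $x_0,x_1,x_2$ is even.

Fix $p\in V_{t,\delta}$. Name the coordinates so that $p$ lies in chart $0$. Any two of the small coordinates of $p$ may serve as $a$ and $b$. Put
\[
\epsilon=|t|^{\delta/2},\qquad \rho=|a(p)|<\epsilon^2,\qquad t(u)=te^{-u_1-\cdots-u_m}\quad(u\in\T^m).
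\]
The equation of $X_t$ gives
\begin{equation}\label{start}
|t(\log y(p))|\leq C\rho\epsilon^2 .
\end{equation}
We always take $t$ small. Constants are independent of $t$, of $p$, of $P$ near $P_0$, and of the length of the chains below.

\subsection{Links}
A {\bf label} of type $k$ is an ordered $m$-tuple $\sigma=(\sigma_1,\dots,\sigma_m)$ of distinct roots of $f_k$. Given $w\in\C^m$, a vector $\pi\in\C^m$ near $\sigma$, and a function $\chi(\zeta)$, consider the curve
\begin{equation}\label{line}
x_{k+1}=1,\qquad x_{k+2}=\zeta,\qquad x_k=\chi(\zeta),\qquad y_j=w_j(1-\zeta/\pi_j).
\end{equation}
Let $H(\zeta)$ be the value of $P$ along it. For $w=0$ and $\chi=0$, the equations
\begin{equation}\label{roots}
H(\pi_1)=\cdots=H(\pi_m)=0
\end{equation}
have the nondegenerate solution $\pi=\sigma$. So they have a unique solution $\pi(w,\chi)$ near $\sigma$ when $w$ is small and $\chi$ is holomorphic and small near the $\sigma_j$. This solution is holomorphic in $(w,\chi)$. Write $w=e^u$ componentwise, and define
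\[
g_\sigma(u)_j=u_j-\log\bigl(-\pi_j(e^u,0)\bigr).
\]
Expanding (\ref{roots}) to first order in $w$ gives
\begin{equation}\label{g}
g_\sigma(u)_j=u_j-\log(-\sigma_j)+\sum_{i\neq j}c_{k,i}(\sigma_i,\sigma_j)e^{u_i}+O(|e^u|^2).
\end{equation}
In the variable $w$, the map $g_\sigma$ is a local biholomorphism at $0$ that preserves each coordinate hyperplane.

Call $u^*\in\T^m$ {\bf admissible} if
\[
|e^{u^*}|\leq\eta_0\qquad\mbox{and}\qquad |t(u^*)|\leq\rho\epsilon .
\]
Here $\eta_0$ is a fixed small constant. We choose it so that, within distance $2$ of admissible points, all $g_\sigma^{\pm1}$ are defined and have bounded derivatives, and the points with $a=b=0$ and $y=e^u$ or $y=e^{g_\sigma(u)}$ lie well inside the charts.

Let $\lambda(u)$ be the logarithm of $t(g_\sigma(u))P$, where $P$ is evaluated in chart $k+1$ at $a=b=0$, $y=e^{g_\sigma(u)}$. For $|u-u^*|<2$, the derivatives of $\lambda$ are bounded and $\re\lambda(u)=\log|t(u^*)|+O(1)$. Fix a constant $C_0$ that exceeds this $O(1)$ bound by $3$.

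\begin{lm}\label{link}
Let $\sigma$ be a label of type $k$ and let $u^*$ be admissible. Put $z_-=\log\rho$ and $z_+=\log(\rho/|t(u^*)|)$. There is a holomorphic map
\[
\Phi:\{z\in\T:\ z_--C_0<\re z<z_++C_0\}\times\{|u-u^*|<2\}\longrightarrow X_t
\]
with the following properties.
\begin{enumerate}
\item For $|\re z-z_-|<C_0$, the point $\Phi(z,u)$ lies in chart $k$, with $b=O(\epsilon)$ and coordinates $(z,u)+O(\epsilon)$.
\item For $|\re z-z_+|<C_0$, the point $\Phi(z,u)$ lies in chart $k+1$, with $b=O(\epsilon)$ and coordinates $(z+\lambda(u),g_\sigma(u))+O(\epsilon)$.
\end{enumerate}
\end{lm}

\pf Put $\zeta=e^z$. Consider holomorphic functions $\chi$ on the annulus, with the norm $\|\chi\|=\sup|\chi|/\max(1,|\zeta|)$. For $\chi$ in a fixed small ball, take $w=e^u$ and $\pi=\pi(w,\chi)$ in (\ref{line}), and set
\[
\tilde\chi(\zeta)=\frac{t(u)H(\zeta)}{\zeta\prod_j(1-\zeta/\pi_j)}.
\]
The $\pi_j$ are distinct, so (\ref{roots}) shows that $\tilde\chi$ is holomorphic. We have $|H|\leq C\max(1,|\zeta|)^N$ and $N-m=3$. Using the maximum principle near the $\pi_j$, we get
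\[
\|\tilde\chi\|\leq C|t(u^*)|\sup\max(|\zeta|,|\zeta|^{-1})\leq C'\epsilon .
\]
By Theorem \ref{EH} there is a fixed point $\chi=\tilde\chi$, holomorphic in $u$, with $\|\chi\|=O(\epsilon)$. The equation $\chi=\tilde\chi$ says that the curve (\ref{line}) lies in $X_t$. This defines $\Phi$.

Near $z_-$ we have $a=\zeta=O(\epsilon)$ and $b=\chi=O(\epsilon)$, which gives 1. Near $z_+$, the coordinates in chart $k+1$ are
\[
a=\chi/\zeta=O(\epsilon),\qquad b=1/\zeta=O(\epsilon),\qquad y_j=w_j(1/\zeta-1/\pi_j).
\]
Since $\pi=\pi(w,0)+O(\epsilon)$, we get $\log y=g_\sigma(u)+O(\epsilon)$. The equation $a=tP/(b\,y_1\cdots y_m)$ then gives $\log a=z+\lambda(u)+O(\epsilon)$.
\qed

\section{Gluing near the vertices of $\partial\Delta$}
Let $S=\{s\in\T:|\re s|<1\}$, and let $\mathcal H$ be the Banach space of bounded holomorphic maps $S\to\C^n$. Laurent expansion in $e^s$ gives a splitting $\mathcal H=\mathcal H_-\oplus\C^n\oplus\mathcal H_+$ with bounded projections. An element $\alpha\in\mathcal H_-$ extends to $\re s>-1$, with $|\alpha(s)|\leq C\|\alpha\|e^{-\re s}$. The same holds for $\mathcal H_+$ with $s$ replaced by $-s$.

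Fix a label $\sigma$ and an admissible centre $u^*$, and write $g=g_\sigma$. The variables of the link are $u$, with $|u-u^*|<1$, and
\[
h=\epsilon^{-1/2}(r,\alpha,\beta)\in\C\oplus\mathcal H_-\oplus\mathcal H_+,\qquad \|h\|<1 .
\]
Put $R=\log\rho-\lambda(u)+r$. Let $A=A(u)$ be the derivative of the map $(z,u)\mapsto(z+\lambda(u),g(u))$. Both $A$ and $A^{-1}$ are bounded. Define
\[
\gamma(z)=\Phi\bigl((z,u)+\alpha(z-\log\rho)+A^{-1}\beta(z-R)\bigr)
\]
for $\log\rho-1<\re z<\re R+1$.

The length of this annulus is at least $\log(1/\epsilon)$. Hence $\beta$ contributes $O(\epsilon)$ at its left end, and $\alpha$ contributes $O(\epsilon)$ at its right end. Terms quadratic in $\alpha$ and $\beta$ are also $O(\epsilon)$. By Lemma \ref{link}, for $s\in S$ we have in the respective charts
\begin{equation}\label{ends}
\begin{aligned}
\gamma(\log\rho+s)&=(\log\rho+s,\ u)+\alpha(s)+E^-(s),\\
\gamma(R+s)&=(\log\rho+s+r,\ g(u))+\beta(s)+E^+(s).
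\end{aligned}
\end{equation}
Here $E^\pm\in\mathcal H$ are holomorphic in $(u,h)$ and have norm $O(\epsilon)$.

A {\bf chain} of length $\ell$ consists of labels $\sigma^{(k)}$ of type $k$ mod $3$ and admissible centres $u_k^*$, for $|k|\leq\ell$. We write $g_k,\gamma_k,\dots$ for the data of link $k$, and $\mathbf s_k=(u_k,h_k)$ for its variables. We impose three kinds of equations.

\medskip
{\it Matching.} For $-\ell\leq k<\ell$ we require $\gamma_k(R_k+s)=\gamma_{k+1}(\log\rho+s)$ on $S$. Decompose
\[
E_k^+-E_{k+1}^-=D_-+(D',D'')+D_+,\qquad D_\pm\in\mathcal H_\pm,\quad (D',D'')\in\C\oplus\C^m .
\]
By (\ref{ends}), the requirement follows from
\[
\beta_k=-D_+,\qquad \alpha_{k+1}=D_-,\qquad r_k=-D',\qquad u_{k+1}=g_k(u_k)+D''.
\]
For $k<0$ we write the last equation as $u_k=g_k^{-1}(u_{k+1}-D'')$.

{\it Ends.} We require $\alpha_{-\ell}=0$, $\beta_\ell=0$ and $r_\ell=0$.

{\it Base point.} By (\ref{ends}) and Rouch\'e's theorem, the first coordinate of $\gamma_0(z)$ equals $\log a(p)$ at a unique point $z_*$ near $\log a(p)$. We require the other coordinates of $\gamma_0(z_*)$ to equal $\log y(p)+q$, where $q\in\C^m$ is a small parameter. This reads $u_0=\log y(p)+q+O(\sqrt\epsilon)$, with an error holomorphic in $\mathbf s_0$.

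\medskip
For $k\neq0$ let $k'$ be the neighbor of $k$ that is closer to $0$. Put $G_k=g_{k-1}$ for $k>0$, and $G_k=g_k^{-1}$ for $k<0$. For $k=0$ put $G_0={\rm id}$ and $u_{0'}=\log y(p)+q$. All the equations together take the form
\begin{equation}\label{sys}
\mathbf s_k=\bigl(G_k(u_{k'}),0\bigr)+E_k(\mathbf s_{k-1},\mathbf s_k,\mathbf s_{k+1}),\qquad |k|\leq\ell .
\end{equation}
The maps $E_k$ are holomorphic and bounded by $C\sqrt\epsilon$. When the chain is lengthened at both ends, $E_k$ is unchanged for $|k|<\ell$.

\begin{lm}\label{curve}
A solution of (\ref{sys}) gives a holomorphic map $F:\{\xi\in\T:|\re\xi|<\ell\}\to X_t$. In the coordinates of chart $0$,
\[
F(0)=(\log a(p),\log y(p)+q),\qquad F'(0)=(1,0)+O(\sqrt\epsilon).
\]
If the solution is holomorphic in $q$, then $F$ is holomorphic in $(\xi,q)$. The same holds for $\ell=\infty$.
\end{lm}

\pf Identify the point $R_k+s$ of link $k$ with the point $\log\rho+s$ of link $k+1$. These identifications are translations, and they are holomorphic in $q$. So $\xi=z-z_*$ extends from link $0$ to a coordinate on the union, and the maps $\gamma_k$ glue. Each link has length greater than $1$. The estimate for $F'(0)$ follows from (\ref{ends}) and the Cauchy estimates.
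\qed

\section{Extension of chains}
We now solve (\ref{sys}) in jets of the parameter $q$, adding one link at each end at every stage. Start with the jet $v_0=\log y(p)+q$. Once a solution $\mathbf s^{\ell-1}$ of length $\ell-1$ has been found, put
\[
v_\ell=g_{\ell-1}\bigl(u^{\ell-1}_{\ell-1}\bigr),\qquad v_{-\ell}=g_{-\ell}^{-1}\bigl(u^{\ell-1}_{-\ell+1}\bigr).
\]
The label $\sigma^{(\ell)}$ may be chosen after seeing $v_\ell$. The label $\sigma^{(-\ell)}$ may be chosen after seeing $v_{-\ell+1}$. The centre $u_k^*$ is the constant term of $v_k$, and we call $v_k$ admissible if $u_k^*$ is. We extend $\mathbf s^{\ell-1}$ by setting $\mathbf s^{\ell-1}_{\pm\ell}=(v_{\pm\ell},0)$.

In this section constants may depend on a number $M$.

\begin{theorem}\label{ext}
For every $M$ there is $C(M)$ such that the following holds for small $t$, with $\theta=C(M)\epsilon^{1/4}$. Suppose that $v_k$ is admissible and of size at most $M$ for all $|k|\leq\ell$. Then (\ref{sys}) has a solution $\mathbf s^\ell$ in jets, with
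\begin{equation}\label{decay}
|\mathbf s^\ell_k-\mathbf s_k^{\ell-1}|\leq4\theta^{1+\ell-|k|},\qquad |\mathbf s_k^\ell-(v_k,0)|\leq8\theta .
\end{equation}
In particular $v_k=G_k(v_{k'})+O(\theta)$ for $k\neq0$.
\end{theorem}

\pf Choose $C(M)$ so that, on jets within $8\theta$ of the $(v_k,0)$, each $E_k$ is bounded by $\theta^2$ and is $\theta^2$-Lipschitz in each argument. The $G_k$ are $C$-Lipschitz there. We argue by induction on $\ell$, starting from $\mathbf s_0^{-1}=(v_0,0)$. Use the weighted norm
\[
\|\mathbf s\|=\max_k\theta^{|k|-\ell}|\mathbf s_k| .
\]

Since $|k'|=|k|-1$, the right side of (\ref{sys}) has Lipschitz constant at most
\[
C\theta+3\theta^2\cdot\theta^{-1}<\tfrac12
\]
in this norm. The extended sequence $\mathbf s^{\ell-1}$ satisfies the equations with $|k|<\ell-1$ exactly. Its error is at most $2\theta^2$ for $|k|=\ell-1$, and at most $\theta^2$ for $|k|=\ell$. So the error has weighted norm at most $2\theta$.

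The contraction principle gives a solution in the ball of radius $4\theta$ around $\mathbf s^{\ell-1}$. This is the first estimate in (\ref{decay}). Summing it over all stages gives the second. The same sum shows that the whole ball lies in the region where our bounds on $E_k$ and $G_k$ apply.
\qed

The labels will give us no control of the transverse volume. Fortunately that quantity does not drift. Let $\mathcal J$ be the space of jets $v:(\C^m,0)\to\T^m$ with $\det Dv=1$ modulo $(q)^n$.

\begin{lm}\label{vol}
In Theorem \ref{ext}, each of the jets $u_k^\ell$ and $g_k(u_k^\ell)$ lies within $O(\theta)$ of $\mathcal J$. Hence so does $v_k$ for $-\ell\leq k\leq\ell+1$.
\end{lm}

\pf The constant term of $\mathbf s^\ell$ solves (\ref{sys}) for $q=0$. By the contraction estimate, the linearized system is invertible there. So there is a holomorphic family of solutions for $q$ near $0$. Its jet is $\mathbf s^\ell$, since the equations determine the Taylor coefficients degree by degree.

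Let $F(\xi,q)$ be the resulting family of curves, defined on the union of all the links. Write
\[
F^*\Omega=J(\xi,q)\,d\xi\wedge dq_1\wedge\cdots\wedge dq_m .
\]
By Cauchy's theorem, the mean of $J$ over a circle $\re\xi={\rm const}$ is a function $I(q)$ that does not depend on the circle. Replacing $\xi$ by $\xi+c(q)$ does not change the form $d\xi\wedge dq_1\wedge\cdots\wedge dq_m$. So we may compute $I$ in the coordinate $s$ at either end of link $k$.

By (\ref{decay}), the jets of $r_k,\alpha_k,\beta_k,E_k^\pm$ are all $O(\theta)$. The denominator in (\ref{Om}) is $1+O(\epsilon)$ at both ends. From (\ref{ends}) we get, modulo $(q)^n$,
\[
I=\det Du^\ell_k+O(\theta)=\det D\bigl(g_k(u^\ell_k)\bigr)+O(\theta).
\]
For $k=0$ this gives $I=1+O(\theta)$. Hence all these determinants are $1+O(\theta)$, uniformly in $k$ and $\ell$.

Finally, let $v$ be a jet of bounded size with $\det Dv=1+O(\theta)$ modulo $(q)^n$. Put $\psi(q)=(\int_0^{q_1}\det Dv\,dq_1,q_2,\dots,q_m)$. Then $\psi={\rm id}+O(\theta)$ and $v\circ\psi^{-1}\in\mathcal J$.
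\qed

\section{Choice of the labels}
A {\bf round} is a sequence of three labels, of types $0,1,2$. A {\bf word} $W$ is a nonempty finite sequence of rounds. Let $g_W$ be the composition of the maps $g_\sigma$, taken in the order in which the labels occur. By (\ref{g}),
\[
g_W(u)=u+\log\mu(W)+\sum_ie^{u_i}\,\omega_i(W)+O(|e^u|^2).
\]
The {\bf multiplier} $\mu(W)\in(\C^*)^m$ is the product of the vectors $(-1/\sigma_j)_j$ over the labels of $W$. The vector $\omega_i(W)\in\C^m$ has $i$-th entry zero, and
\begin{equation}\label{coc}
\omega_i(W_1W_2)=\omega_i(W_1)+\mu_i(W_1)\,\omega_i(W_2).
\end{equation}
Call $W$ {\bf neutral} if $\mu(W)=(1,\dots,1)$. In the next two lemmas $P=P_0$.

\begin{lm}\label{mult}
The multipliers of words form a dense subgroup $\Gamma\subset(\C^*)^m$. For each $i$, the vectors $\omega_i(W)$ of neutral words span the hyperplane of vectors with $i$-th entry zero.
\end{lm}

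\pf The product of $-1/\sigma$ over all roots of $f_k$ is $P(o_{k+2})/P(o_{k+1})$. The product of these three numbers is $1$. Given a round, extend each of its labels to an ordering of all $N$ roots. Shift the three orderings cyclically, and take the first $m$ entries of each. The $N$ rounds obtained in this way include the given one, and together they form a neutral word. So the semigroup $\Gamma$ is a group.

Take two rounds that differ only in the $j$-th entry of their first labels, where they have $\sigma'$ and $\sigma''$. The quotient of their multipliers is $\sigma''/\sigma'$ in position $j$ and $1$ elsewhere. Any two roots of $f_0$ can occur in this way. So $\Gamma$ is dense by (G2).

Now let $j\neq i$, and let $W_1,W_2$ be two such rounds. They have the same $\mu_i$. We may assume $\mu_i\neq1$, after changing the second label in both. By (\ref{g}), (\ref{coc}) and (G3), $\omega_i(W_1)-\omega_i(W_2)$ is a nonzero multiple of the $j$-th basis vector. Choose $W_3$ so that $W_1W_2W_3$ is neutral. Then $W_2W_1W_3$ is neutral too, and
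\[
\omega_i(W_1W_2W_3)-\omega_i(W_2W_1W_3)=(1-\mu_i)\bigl(\omega_i(W_1)-\omega_i(W_2)\bigr).
\]
So the span contains the $j$-th basis vector.
\qed

Let $\mathcal G$ be the group of automorphisms of $\T^m$ generated by the translations and by the shears $u_j\mapsto u_j+ce^{u_i}$, where $i\neq j$ and $c\in\C$. Put $\mathbf 1=(1,\dots,1)$. For $\eta>0$ let
\[
g_W^\eta(u)=g_W(u+\mathbf 1\log\eta)-\mathbf 1\log\eta .
\]
We say that $g_W^\eta$ is defined on a set if all intermediate positions, before rescaling, satisfy $|e^u|<\eta_0/2$. We use the same convention for its inverse.

\begin{lm}\label{approx}
Let $G\in\mathcal G$, let $Q\subset\T^m$ be compact, and let $\kappa>0$. For every sufficiently small $\eta$ there is a word $W$ such that $g_W^\eta$ is defined on $Q$ and is within $\kappa$ of $G$ there. The same holds with $(g_W^\eta)^{-1}$ in place of $g_W^\eta$.
\end{lm}

\pf The holomorphic maps $G:\T^m\to\T^m$ that have the first property, for all $Q$ and $\kappa$, form a semigroup. This semigroup is closed under locally uniform limits. For a fixed word, $g_W^\eta$ tends to the translation by $\log\mu(W)$ as $\eta\to0$. So the semigroup contains all translations, by Lemma \ref{mult}.

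Let $W$ be neutral. Then $g_W^\eta(u)=u+\eta\sum_ie^{u_i}\omega_i(W)+O(\eta^2)$ locally uniformly. Given $\Lambda\in\Gamma$, choose words $W',W''$ with multipliers $\Lambda,\Lambda^{-1}$. Consider the words $W'W^{\lfloor1/\eta\rfloor}W''$. By the convergence of Euler's method, their rescaled maps converge to the time one flow of the vector field
\[
\sum_i\Lambda_ie^{u_i}\omega_i(W),
\]
uniformly on any compact set on which this flow exists.

Fix $i$ and $c$. Choose $\Lambda$ with $\Lambda_i$ close to $c$ and all other entries close to $0$. The field $ce^{u_i}\omega_i(W)$ is complete, because the $i$-th entry of $\omega_i(W)$ is zero. So the flow above exists on $Q$ and is close to
\[
u\mapsto u+ce^{u_i}\omega_i(W).
\]
This map therefore belongs to the semigroup. For fixed $i$, these maps compose by adding the vectors $c\,\omega_i(W)$. By Lemma \ref{mult} we obtain all shears, and hence all of $\mathcal G$.

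For the last statement, approximate $G^{-1}$ on a compact neighborhood of $G(Q)$ and invert.
\qed

\begin{lm}\label{trans}
The group $\mathcal G$ acts transitively on $\mathcal J$ by composition.
\end{lm}

\pf Let $\mathfrak g$ be the Lie algebra generated by the fields $\partial_j$ and $e^{u_i}\partial_j$ with $i\neq j$. Its elements are divergence free, and it is invariant under translations. Let $\mathfrak g_d$ be the space of leading terms of those elements that vanish to order at least $d$ at $u=0$. It consists of homogeneous fields of degree $d$.

The space $\mathfrak g_0$ contains all $\partial_j$. The space $\mathfrak g_1$ contains all $u_i\partial_j$ with $i\neq j$, so it equals $\mathfrak{sl}_m$. Since $m\geq2$, we can bracket $e^{u_2}\partial_1$ with $e^{u_1}\partial_2$ repeatedly. After $l$ brackets we get a nonzero multiple of $e^{lu_1+u_2}(\partial_1-l\partial_2)$. Thus $\mathfrak g$ is infinite dimensional, and $\mathfrak g_d\neq0$ for infinitely many $d$. Bracketing with the $\partial_j$ lowers the degree, so $\mathfrak g_d\neq0$ for every $d$.

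The divergence free homogeneous fields of degree $d$ form an irreducible $\mathfrak{sl}_m$-module. So $\mathfrak g_d$ contains all of them. Hence, at every point, the $n$-jets of elements of $\mathfrak g$ are all the $n$-jets of divergence free fields. This says that $\mathfrak g$ spans every tangent space of $\mathcal J$.

The flows of the generators of $\mathfrak g$ lie in $\mathcal G$. By the Chow-Rashevskii theorem, the orbits of $\mathcal G$ in $\mathcal J$ are open. The space $\mathcal J$ is connected, since it retracts onto $\T^m\times SL_m(\C)$. So there is only one orbit.
\qed

\begin{theorem}\label{steer}
There is a number $M$ with the following property. For $P$ near $P_0$, small $t$ and every $p\in V_{t,\delta}$, the labels $\sigma^{(k)}$, $k\in\Z$, can be chosen so that every $v_k$ is admissible and of size at most $M$.
\end{theorem}

\pf Let $\iota$ be the jet $q\mapsto q$, and let $\mathcal K$ be the closed ball of radius $\kappa=1/10$ around it. We prepare two finite sets of words for $P_0$.

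\medskip
{\it Words for holding the position.} By Lemma \ref{trans}, each jet in the compact set $\mathcal J\cap\mathcal K$ is sent to $\iota$ by some element of $\mathcal G$. So there are $\kappa'>0$ and finitely many elements of $\mathcal G$ with this property: each jet of $\mathcal K$ within $\kappa'$ of $\mathcal J$ is sent to within $\kappa/4$ of $\iota$ by one of them.

Apply Lemma \ref{approx} and the Cauchy estimates. For each small $\eta$ we get a finite set of words $\mathcal W_\eta$ such that each of these jets is sent to within $\kappa/2$ of $\iota$ by some $g_W^\eta$, and also by some $(g_W^\eta)^{-1}$, with $W\in\mathcal W_\eta$.

\medskip
{\it Words for travelling.} By Lemma \ref{mult} there is a finite set of words $\mathcal W$, independent of $\eta$, with this property: every vector of norm at most $2$ is within $\kappa/10$ of $\log\mu(W)$ for some $W\in\mathcal W$.

\medskip
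We will fix $\eta$ below, then $M$, then the neighborhood of $P_0$ and the bound on $t$. The number $M$ exceeds by $1$ the sizes of all jets met when we apply these finitely many words, or their inverses, to jets whose nonconstant part is within $\kappa$ of $\iota$ and whose constant terms are those used below. The words depend continuously on $P$, so the approximations above persist for $P$ near $P_0$, with arbitrarily small loss.

We describe the choices for $k\geq0$. For $k<0$ one uses the inverse maps in the same way. The argument is an induction on $\ell$. As long as the conclusion holds, Theorem \ref{ext} shows that each link acts on the current jet by $g_\sigma$, up to an error $O(\theta)$.

\medskip
{\it First stage.} Choose points $c_0,\dots,c_L$ in $\T^m$ with steps of length at most $1$, as follows. Start at $c_0=\log y(p)$. Move to $\mathbf 1\log|t|^\delta$ without decreasing the real part of any entry. Then move along the diagonal to $c_L=\mathbf 1\log\eta$, by unit steps except for the last. Since $|y_j(p)|\geq|t|/C$, we can take $L=O(|\log|t||)$. Also
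\[
\sum_l|e^{c_l}|=O\bigl(|t|^\delta\,|\log|t||\bigr)+O(\eta).
\]

Suppose that the constant term of the current jet is within $\kappa/2$ of $c_l$. Choose the word of $\mathcal W$ whose translation brings it closest to $c_{l+1}$. By (\ref{g}), the actual effect of this word on the jet differs from that translation by $O(|e^{c_l}|)+O(\theta)$. So the new constant term is within $\kappa/2$ of $c_{l+1}$.

Translations do not alter the nonconstant part of a jet. Its total change during this stage is therefore at most
\[
C\eta+O\bigl((|t|^\delta+\theta)\,|\log|t||\bigr),
\]
where $C$ does not depend on $\eta$ or $M$. Fix $\eta$ so small that $C\eta<\kappa/4$, that the preceding estimates hold, and that all positions in this stage satisfy $|e^u|\leq\eta_0$. For small $t$, the stage ends with a jet $v_k$ such that $v_k-\mathbf 1\log\eta\in\mathcal K$.

\medskip
{\it Second stage.} Suppose $v_k-\mathbf 1\log\eta\in\mathcal K$ at the end of a word. By Lemma \ref{vol}, this jet is within $\kappa'$ of $\mathcal J$ when $t$ is small. Apply a word of $\mathcal W_\eta$ that sends it to within $\kappa/2$ of $\iota$. The words have bounded length, so the accumulated error is $O(\theta)$. The new jet therefore lies in $\mathcal K$ again. We repeat this forever.

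\medskip
In both stages the sizes are at most $M$, and the centres satisfy $|e^{u_k^*}|\leq\eta_0$. Every entry of $\re u_k^*$ is at least the corresponding entry of $\re\log y(p)$, minus a constant. By (\ref{start}), $|t(u_k^*)|\leq C\rho\epsilon^2\leq\rho\epsilon$. So every $v_k$ is admissible, which closes the induction.
\qed

\section{Kobayashi pseudovolume and pseudodistance near the large complex limit}
Fix $t$ small, fix $p\in V_{t,\delta}$, and choose the labels by Theorem \ref{steer}. Theorem \ref{ext} then gives a solution in jets of every length. We first turn it into an actual family of curves.

\begin{theorem}\label{fam}
There is $c>0$ such that, for every $\ell\geq1$, the system (\ref{sys}) of length $\ell$ has a solution that is holomorphic in $q$ on the polydisc $|q|<c\,\ell^{-1/n}$.
\end{theorem}

\pf Represent the jet $\mathbf s^\ell_k$ by a polynomial $\hat{\mathbf s}_k=(\hat u_k,\hat h_k)$ of degree at most $n$. These polynomials have bounded size. By Lemma \ref{vol}, $\det D\hat u_k(0)$ is close to $1$. So $\hat u_k$ is a biholomorphism with bounded inverse on a ball whose radius is independent of $k$ and $\ell$. On such a ball the polynomials satisfy (\ref{sys}) up to $O(|q|^{n+1})$. Put $\hat u_{0'}(q)=\log y(p)+q$.

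We allow the parameter to drift along the chain. Let $|q|<\varrho$. Take unknowns $d_k\in\C^m$ and $e_k$ of norm less than $\nu$, and put
\[
q^{(0')}=q,\qquad q^{(k)}=q^{(k')}+d_k,\qquad
\mathbf s_k=\bigl(\hat u_k(q^{(k)}),\ \hat h_k(q^{(k)})+e_k\bigr).
\]
If $(\ell+1)\nu\leq\varrho$, then $|q^{(k)}|<2\varrho$ for all $k$. Write $E_k=(E_k^u,E_k^h)$. The sequence $\mathbf s$ solves (\ref{sys}) if $(d,e)$ is a fixed point of the map
\begin{align*}
\tilde d_k&=\hat u_k^{-1}\Bigl(G_k\bigl(\hat u_{k'}(q^{(k')})\bigr)+E^u_k(\mathbf s)\Bigr)-q^{(k')},\\
\tilde e_k&=E_k^h(\mathbf s)-\hat h_k(q^{(k)}).
\end{align*}

For $|j-k|\leq1$, the point $\mathbf s_j$ is within $O(\nu)$ of both $\hat{\mathbf s}_j(q^{(k')})$ and $\hat{\mathbf s}_j(q^{(k)})$. Use the former to estimate $\tilde d_k$ and the latter to estimate $\tilde e_k$. Since $E_k$ is $\theta^2$-Lipschitz, we get
\[
|\tilde d_k|,\ |\tilde e_k|\leq C_1\bigl(\varrho^{n+1}+\theta^2\nu\bigr),
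\]
with $C_1$ independent of $k$, $\ell$ and $t$.

Take $\nu=4C_1\varrho^{n+1}$, and assume $t$ is so small that $C_1\theta^2<1/4$. Then the map sends the ball of radius $\nu$ into the ball of radius $\nu/2$. The condition $(\ell+1)\nu\leq\varrho$ holds for $\varrho=c\,\ell^{-1/n}$ with $c$ small. Theorem \ref{EH} completes the proof.
\qed

\noindent{\bf Proof of Theorem \ref{main}:} 1. Let $F(\xi,q)$ be the family given by Theorem \ref{fam} and Lemma \ref{curve}. Lift $\xi$ from $\T$ to $\C$, and define
\[
\mathbb{D}^n\longrightarrow X_t,\qquad (\xi,q)\longmapsto F\bigl(\ell\xi,\ c\,\ell^{-1/n}q\bigr).
\]
This map sends $0$ to $p$. By Lemma \ref{curve}, its Jacobian at $0$, in the coordinates $(\log a,\log y)$, has modulus
\[
\bigl(1+O(\sqrt\epsilon)\bigr)\,\ell\,\bigl(c\,\ell^{-1/n}\bigr)^{n-1}\geq\tfrac12c^{n-1}\ell^{1/n}.
\]
Here $t$ and $p$ are fixed while $\ell$ is arbitrary. Hence $\Psi_{X_t}(p)=0$.

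\medskip
2. By (\ref{decay}), the constant term of $\mathbf s^\ell_k$ converges as $\ell\to\infty$, for each $k$. The limit solves (\ref{sys}) for all $k\in\Z$, with $q=0$. Lemma \ref{curve} gives a holomorphic map $\T\cong\C^*\to X_t$ through $p$. Its tangent vector at $p$ is $\partial/\partial\log a+O(\sqrt\epsilon)$.

Now keep $b$ fixed, and let $a$ run through the other $n$ small coordinates of $p$. The logarithms of these $n$ coordinates form a chart at $p$. In this chart the $n$ tangent vectors are close to the standard basis, so they are independent.

\medskip
3. Apply 2 with $\delta/2$ in place of $\delta$. For a fixed point $p_0$, the function $d_{X_t}(p_0,\cdot)$ is locally Lipschitz, and it is constant along every curve $\C^*\to X_t$. At each point of $V_{t,\delta/2}$ where it is differentiable, its differential therefore vanishes on $n$ independent complex lines. By Rademacher's theorem, the function is locally constant on $V_{t,\delta/2}$.

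In the chart at each coordinate point, consider the set
\[
|a|,\ |y_j|,\ |t/(ay_1\cdots y_m)|<|t|^{2\delta/3}.
\]
It is connected, because it is convex in the logarithms of the moduli. For small $t$ it lies in $V_{t,\delta/2}$, and it contains the part of $V_{t,\delta}$ in that chart. So $d_{X_t}(p_0,\cdot)$ is constant on it.

Finally, take the curve through $p\in V_{t,\delta}$ constructed in 2. At the right end of link $0$ it lies in the chart at $o_2$. There $|a|$, $|y_j|$ and $|t/(ay_1\cdots y_m)|$ are all $O(|t|^\delta)$, by (\ref{start}) and (\ref{ends}). So the curve joins $p$ to the connected set at $o_2$. Any of the small coordinates of $p$ may be chosen as $x_2$. Hence the constants attached to all the coordinate points agree, and $d_{X_t}$ vanishes on $V_{t,\delta}\times V_{t,\delta}$.
\qed

\noindent{\bf Proof of Corollary \ref{open}:} Fix $\delta$ and a small $t\neq0$. The forms $z_0\cdots z_{n+1}-tP$ with $P\in\mathcal U$ fill an open subset of the space of forms of degree $n+2$. Those that define smooth hypersurfaces are open and dense in it. For each of them $V_{t,\delta}$ is a nonempty open set, and $\Psi_{X_t}$ vanishes on it.
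\qed

\end{document}
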